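\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{condition}[proposition]{Condition}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Localized relative entropies and hydrodynamic large deviations of asymmetric particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Large deviations from the Euler-scale hydrodynamic limit are studied for one-dimensional conservative particle systems with product stationary distributions and strictly convex or concave flux. The upper bound with the Jensen--Varadhan rate function is proved for general local rates, and the matching lower bound for attractive rates. In particular, the full large deviation principle holds for every irreducible finite range exclusion process with nonzero drift. No exact formulas are used. The analysis rests on the descent property of the relative entropy of the particle system, localized by weights that depend on the height function.
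\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification.} Primary: 60K35, 60F10; Secondary: 35L65, 82C22.

\medskip
\noindent\emph{Key Words and Phrases.} Exclusion process, hydrodynamic limit, large deviations, Jensen--Varadhan functional, relative entropy, Lyapunov functions, time reversal.

\section{Introduction}

We consider particles on $\Z$, at most $K$ to a site, which are rearranged by local random moves. A configuration $\eta$ is described by a height function $h$ with $h_i-h_{i-1}=\eta_i$. The height $h_i$ drops by one each time a particle crosses from the left of $i+\frac12$ to the right, and rises by one at each opposite crossing. Scaling space, time and height by $N$ produces a random function $H^N(t,x)$. For large classes of models (see \cite{Rez,BGRS}), $H^N$ converges to the viscosity solution of
\begin{equation}\label{HJ}
\partial_tH+J(\partial_xH)=0,
\end{equation}
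where $J(u)$ is the equilibrium current at density $u$.

Equation \eqref{HJ} has many other solutions in the almost everywhere sense. Jensen \cite{Jen} and Varadhan \cite{Var} proposed that these are the deviations whose probability is exponentially small in $N$. Let $s$ be the equilibrium rate function for the density and let $q'=s'J'$. The proposed cost of a solution $H$ is the mass of the positive part of the entropy production
\begin{equation}\label{prod}
m_H\doteq\partial_ts(\partial_xH)+\partial_xq(\partial_xH).
\end{equation}

For the nearest neighbor totally asymmetric exclusion process (TASEP), the upper bound was proved in \cite{Jen,Var}, and the lower bound for special profiles in \cite{Jen,Vil}. Quastel and Tsai \cite{QT} completed the large deviation principle (LDP) for TASEP using the determinantal formula of \cite{MQR}. The same functional is expected to govern general asymmetric systems. It is used for this purpose in \cite{BD}, and it arises for conservation laws with vanishing viscosity and noise \cite{BBMN,Mar}, where the lower bound is obtained for a restricted class of solutions. For nearest neighbor exclusion with jumps in both directions, the tail of the height at one point was computed from exact formulas in \cite{DZ}. To our knowledge the full LDP has not been established for any asymmetric lattice gas other than TASEP.

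\subsection{Discussion of main results}

We assume that a product measure is stationary and that $J$ is strictly convex or strictly concave. Theorem \ref{thm:upper} gives the Jensen--Varadhan upper bound for arbitrary irreducible local rates. Theorem \ref{thm:ldp} gives the full LDP, from any deterministic initial profile, when the rates are attractive. This covers exclusion processes with any irreducible finite range jump law of nonzero mean, as well as models with several particles per site. We do not prove the lower bound for rates that are not attractive.

The starting point is an idea of Budhiraja, Dupuis, Fischer and Ramanan \cite{BDFR}. To find a Lyapunov function for a nonlinear limit equation, they go back to the linear $N$-particle process, for which relative entropy with respect to the stationary distribution decreases. They then identify the limit of the scaled relative entropies of product laws with a large deviation rate function. In the present setting the corresponding limit is $\int s(\partial_xH)\,dx$, and its descent says that $m_H$ has nonpositive total mass. The Jensen--Varadhan functional requires a local version of this statement.

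We obtain one by expanding relative entropy with the chain rule, from left to right, and giving the $i$th term a weight that depends on $t$, $i$ and $h_i$. The height $h_i$ is determined by the sites already revealed, so the descent property survives. Dependence on $h_i$ is what rules out oscillations of the density, and it takes the place of a two-block estimate.

The lower bound has two ingredients. The first is deterministic: from every point one can draw a backward segment whose cost, when it is made into a nonentropic shock, is at most the positive entropy production in the backward cone. The second is that such a segment can be realized at exactly this cost. Time reversal expresses the cost as a difference of two limiting relative entropies, and a coupling makes the estimate uniform in the initial configuration.

Several tools are borrowed. Test functions that depend on the potential $H$ come from De Lellis, Otto and Westdickenberg \cite{DOW}, and the commutation relation they produce is Tartar's \cite{Tar}. Compensated compactness was applied to particle systems with an added strong viscosity in, e.g., \cite{FT}. Limits of specific entropies were studied in \cite{Kos}, and time reversal is already central in \cite{Jen,Var}. Realizing a deviation by a finite network of paths follows the treatment of the directed landscape in \cite{DDV}. Other debts are noted where they occur.

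\subsection{Outline of the paper and common notation}

Section \ref{sec:model} describes the model and the rate function. Section \ref{sec:descent} proves the localized descent property and the upper bound. Section \ref{sec:paths} contains the deterministic estimate. Section \ref{sec:attr} treats attractive systems and ends with some remarks.

Relative entropy is denoted by $R(\cdot\Vert\cdot)$, and $\|\cdot\|_W$ is the supremum norm on a set $W$. A law on the single site space and its products are denoted by the same symbol. Probabilities $p_N$ are called superexponentially small if $N^{-1}\log p_N\to-\infty$. Constants $C$ do not depend on $N$ and may change from line to line.

\section{Background and Model Description}\label{sec:model}

\subsection{Description of the particle system}

Let $\X=\{0,\dots,K\}$ and fix $r\ge2$. For a word $\sigma\in\X^n$ let $|\sigma|$ be the sum of its letters. We are given rates $c(\sigma,\sigma')\ge0$, $\sigma,\sigma'\in\X^r$, which vanish unless $\sigma\ne\sigma'$ and $|\sigma|=|\sigma'|$. The sites $k+1,\dots,k+r$ form \emph{window} $k$. Each triple $(k,\sigma,\sigma')$ carries an independent Poisson clock of rate $Nc(\sigma,\sigma')$. If window $k$ contains $\sigma$ when this clock rings, then $\sigma$ is replaced by $\sigma'$. We call this a \emph{move}. The generator is written $N\cL=N\sum_k\cL_k$.

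A move in window $k$ leaves $h_i$ unchanged for $i\le k$ and for $i\ge k+r$. It lowers $\sum_ih_i$ by the displacement $d(\sigma,\sigma')\doteq\sum_jj(\sigma'_j-\sigma_j)$. Set $H^N(t,i/N)=h_i(t)/N$ and interpolate linearly in space. Fix $T>0$. We regard $H^N$ as an element of the Skorohod space $D([0,T]:C(\R))$, where $C(\R)$ has the topology of locally uniform convergence. At a continuous function $H$, the sets $\{\|\cdot-H\|_W<\delta\}$ with $W$ compact form a neighborhood base. The initial heights are deterministic, and $H^N(0,\cdot)\to H_0$ in $C(\R)$.

Let $\nu$ be a law on $\X$ with full support and let $\Lambda(\lambda)\doteq\log\sum_ie^{\lambda i}\nu(i)$. For $u\in(0,K)$ define $\lambda=\lambda(u)$ by $\Lambda'(\lambda)=u$, and let $\nu_u(i)=e^{\lambda i-\Lambda(\lambda)}\nu(i)$. We write $u(\lambda)$ for the inverse of $\lambda(u)$, put $\nu_0=\delta_0$ and $\nu_K=\delta_K$, and denote expectation under $\nu_u$ by $\langle\cdot\rangle_u$. The flux is
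\[
J(u)\doteq\sum_{\sigma,\sigma'}\nu_u(\sigma)c(\sigma,\sigma')d(\sigma,\sigma').
\]
Using $e^{\pm\lambda}$ as a parameter near the endpoints, one sees that $\nu_u$ and $J$ are smooth on $[0,K]$, and that $\lambda(u)-\log(u/(K-u))$ is smooth there too. Also $J(0)=J(K)=0$. Let $V\doteq\max|J'|$.

\begin{condition}\label{cond:basic}
(a) The product measure $\nu$ is stationary.

(b) There is $r'$ such that two configurations which differ by the transfer of one particle between sites $i$ and $i+1$ can be joined by moves of positive rate, and reversals of such moves, with windows in $[i-r',i+r']$.

(c) $J$ is strictly convex on $[0,K]$.
\end{condition}

This condition is in force throughout. The reflection $H(t,x)\mapsto-H(t,-x)$ changes $J$ into $-J$ and preserves the rate function defined below. Our theorems therefore also apply to strictly concave fluxes. For the lower bound we add the following.

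\begin{condition}\label{cond:attr}
A particle jumps from $i$ to $j$ at rate $Np(j-i)b(\eta_i,\eta_j)$. Here $p$ is a finitely supported law on $\Z\setminus\{0\}$ with $\sum_{n\ge1}(p^{*n}(z)+p^{*n}(-z))>0$ for all $z\neq0$. The function $b$ is nondecreasing in its first argument and nonincreasing in its second, and $b(m,n)>0$ if and only if $m>0$ and $n<K$.
\end{condition}

Such a jump is viewed as a move in the window that begins at $\min(i,j)$. Condition \ref{cond:attr} implies Condition \ref{cond:basic}(b). Indeed, there is a directed path of allowed jumps between $i$ and $i+1$, and both configurations can be driven to the one in which the particles on this path are packed toward its end.

Both conditions hold, up to reflection, for $b(m,n)=m(K-n)$ when $\bar p\doteq\sum_zzp(z)\ne0$. In this case $\nu$ is binomial and $J(u)=\bar p\,u(K-u)$. The choice $K=1$ is the exclusion process. Other rates $b$ with product stationary measures are given in \cite{Coc}.

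\subsection{Equilibrium quantities and the rate function}

Define
\[
s(u)\doteq R(\nu_u\Vert\nu)=\lambda u-\Lambda(\lambda),\qquad q(u)\doteq\int_0^u\lambda(z)J'(z)\,dz .
\]
Both are continuous on $[0,K]$, and $s'=\lambda$. The adjoint rates are $c^*(\sigma,\sigma')\doteq c(\sigma',\sigma)\nu(\sigma')/\nu(\sigma)$. They satisfy Condition \ref{cond:basic}(a),(b) and have flux $-J$. Let $e(\sigma)\doteq\sum_{\sigma'}(c^*(\sigma,\sigma')-c(\sigma,\sigma'))$, and let $e_k$ be $e$ evaluated on window $k$. The next lemma is a form of the Onsager relation of \cite{TV}.

\begin{lemma}\label{lem:g}
There is a function $g$ on $\X^{r-1}$ such that $e_k=g_k-g_{k+1}$, where $g_k\doteq g(\eta_{k+1},\dots,\eta_{k+r-1})$. For local $F$ we have $\langle\cL F\rangle_u=0$. Moreover, $G(u)\doteq\langle g\rangle_u$ satisfies
\begin{equation}\label{thermo}
\frac{dG}{d\lambda}=-J,\qquad q=G+\lambda J,\qquad uq-Js=uG+\Lambda J,
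\end{equation}
where $\lambda J$ and $\Lambda J$ are taken to be $0$ at $u=0,K$.
\end{lemma}

\begin{proof}
Moves conserve particles, so $\langle\cL_kF\rangle_u=\langle Fe_k\rangle_u$ for every $u$. Stationarity of $\nu$ thus gives $\sum_kE_\nu[e_k\mid\eta_1,\dots,\eta_n]=0$ for all $n$, with only finitely many nonzero terms. Let $g\doteq\sum_{k\ge0}E_\nu[e_k\mid\eta_1,\dots,\eta_{r-1}]$. The case $n=r-1$ shows that the corresponding sum over $k<0$ is $-g$. The case $n=r$ then reads $e_0-g_0+g_1=0$. Add a constant to $g$ so that $G(0)=0$. Telescoping gives $\langle\cL F\rangle_u=0$. Finally,
\[
J=\sum_{j=1}^rj\langle\eta_j(g_0-g_1)\rangle_u=-\sum_{j=1}^{r-1}\mathrm{Cov}_u(\eta_j,g_0)=-\frac{dG}{d\lambda},
\]
and the other two identities follow.
\end{proof}

Let $\bar c\doteq\sum_{\sigma,\sigma'}c(\sigma,\sigma')$ and $C_0\doteq2Kr^2\bar c\geq\max|J|$. Let $\K$ be the compact set of Lipschitz functions $H$ on $[0,T]\times\R$ with $H(0,\cdot)=H_0$, $0\le\partial_xH\le K$ and $|\partial_tH|\le C_0$. If $H\in\K$ solves \eqref{HJ} a.e., define
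\[
I(H)\doteq\sup\{m_H(\phi):\phi\in C_c^\infty((0,T)\times\R),\ 0\le\phi\le1\},
\]
where $m_H$ is the distribution \eqref{prod}. Set $I(H)=\infty$ for all other $H$. If $I(H)<\infty$, then $m_H$ has order zero. It is then a Radon measure on $(0,T)\times\R$, and $I(H)$ is the mass of its positive part $m_H^+$.

\subsection{Two estimates for the Poisson clocks}

\begin{lemma}\label{lem:clocks}
The following hold uniformly in the initial configuration.

(a) For $\ell,\delta>0$, outside an event of superexponentially small probability, $|H^N(t,x)-H^N(t',x)|\le C_0|t-t'|+\delta$ for all $|x|\le\ell$ and $t,t'\le T$.

(b) Let $B\subset\R$ be a finite union of intervals, and suppress all clocks whose windows meet $NB$. Outside an event of probability at most $Ce^{-N\tau\kappa(v)}$, where $\kappa(v)\doteq v/r-2r\bar c$, this does not change $H^N(t,x)$ for $t\le\tau$ and $\operatorname{dist}(x,B)\ge v\tau$. The constant $C$ depends only on the number of intervals.
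\end{lemma}

\begin{proof}
(a) Cover the region by space-time squares of side $\eps$. Except with probability $e^{-N^2/C}$, each contains at most $2\bar c\eps^2N^2$ rings. In that case the average of $H^N$ over a spatial side varies by at most $C_0\eps+O(1/N)$ during the corresponding time interval. This average differs from $H^N$ by at most $K\eps$.

(b) Each edge of the region of disagreement advances by at most $r$ sites at a time, at rate at most $Nr\bar c$. Apply the exponential Chebyshev inequality to the resulting Poisson variable.
\end{proof}

By (a) and the Arzel\`a--Ascoli theorem, $H^N$ lies in any given neighborhood of $\K$ except with superexponentially small probability. It therefore suffices to estimate the probabilities of small neighborhoods of points of $\K$.

\section{Descent Property of Localized Relative Entropy}\label{sec:descent}

Condition \ref{cond:attr} is not used in this section or the next.

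\subsection{The conditioned system}

Fix $H\in\K$ and $W=[0,T]\times W_0$, with $W_0$ a compact interval. Suppose that
\[
I_W\doteq-\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\log P(\|H^N-H\|_W\le\delta)<\infty .
\]
By Lemma \ref{lem:clocks}(b), we may suppress all clocks outside a sufficiently long interval without changing $I_W$. After a translation, the system then lives on the sites $1,\dots,M$, where $M=\ell N$ and $W_0\subset(0,\ell)$. The windows are $k=0,\dots,M-r$, and $h_i=h_0+\eta_1+\dots+\eta_i$ with $h_0$ constant.

Choose a subsequence and $\delta_N\to0$ such that the events $A_N=\{\|H^N-H\|_W\le\delta_N\}$ satisfy $-N^{-1}\log P(A_N)\to I_W$. Let $P_\nu$ be the law of the same dynamics started from $\nu$, and set
\[
Q^N\doteq(1-N^{-1})P(\cdot\mid A_N)+N^{-1}P_\nu .
\]
In the rest of this section $E$ is expectation under $Q^N$. Let $\mu_t$ be the law of $\eta(t)$ under $Q^N$ and $f_t=\mu_t/\nu$. For fixed $N$, $f_t$ is positive and Lipschitz in $t$. Note that $0\le R(\mu_t\Vert\nu)\le CN$.

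If $F_t(\eta)$ is Lipschitz in $t$, then
\begin{equation}\label{FK}
E\Big[F_T-F_0-\int_0^T\big(\partial_tF_t+Ne^{-F_t}\cL e^{F_t}\big)\,dt\Big]\le-\log P(A_N),
\end{equation}
with all functions evaluated along the process. Indeed, the exponential of the bracket has mean one under both $P$ and $P_\nu$, so \eqref{FK} follows from Jensen's inequality.

Define
\[
\mathcal D_k(t)\doteq\sum_{\eta,\sigma'}\nu(\eta)c(\sigma,\sigma')\big(\sqrt{f_t(\eta')}-\sqrt{f_t(\eta)}\big)^2 .
\]
Here and below, $\sigma$ is the content of window $k$ in $\eta$, and $\eta'$ is the result of replacing it by $\sigma'$. For $F_t=\frac12\log f_t$ we have $E[\partial_tF_t]=0$ and $E[e^{-F_t}\cL_ke^{F_t}]=\frac12(E[e_k]-\mathcal D_k)$. Since $\sum_ke_k$ telescopes, \eqref{FK} yields
\begin{equation}\label{dir}
\int_0^T\sum_k\mathcal D_k(t)\,dt\le C .
\end{equation}

\subsection{Limits of conditional laws}

Extend configurations by zero outside $\{1,\dots,M\}$. Let $\Pi_k$ be the conditional law under $\mu_t$ of $(\eta_{k+1},\eta_{k+2},\dots)$ given $(\eta_i)_{i\le k}$. Choose $t\in[0,T]$ and $k\in\{0,\dots,M-1\}$ uniformly, and then $\eta$ with law $\mu_t$. The random element
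\[
\big(t,\ k/N,\ h_k/N,\ (\eta_{k+i})_{i\in\Z},\ \Pi_k\big)
\]
takes values in a fixed compact metric space. Along a further subsequence it converges in law to some $(t,x,h,\xi,\Pi)$. The following is a conditional version of the one-block estimate of \cite{GPV}.

\begin{lemma}\label{lem:loceq}
Almost surely $\Pi=\nu_u$ for some random $u\in[0,K]$.
\end{lemma}

\begin{proof}
Two facts pass directly to the limit. The law of $\xi$ is shift invariant, and $\Pi$ is the conditional law of $(\xi_i)_{i>0}$ given $\Pi$ and $(\xi_i)_{i\le0}$.

Let $\omega,\omega'\in\X^n$ differ by one nearest neighbor transfer. Condition \ref{cond:basic}(b) and the Cauchy--Schwarz inequality give, for $k$ away from the ends,
\[
E\Big|\frac{\Pi_k(\omega)}{\nu(\omega)}-\frac{\Pi_k(\omega')}{\nu(\omega')}\Big|
\le C_n\sum_{|j-k|\le n+r'+1}\sqrt{\mathcal D_j(t)} .
\]
By \eqref{dir} the average of the right side over $t$ and $k$ is $O(N^{-1/2})$. Hence, almost surely, $\Pi(\omega)/\nu(\omega)$ depends on $\omega\in\X^n$ only through $|\omega|$. In particular $\Pi$ is exchangeable, and so it is a mixture of i.i.d.\ laws.

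By the ergodic theorem, the frequencies of letters in $(\xi_i)_{i>0}$ equal those in $(\xi_i)_{i\le0}$. They are therefore constant under $\Pi$, and $\Pi$ is i.i.d., with marginal $\rho$, say. Taking $n=2$, we see that $\rho(i)\rho(j)/(\nu(i)\nu(j))$ depends only on $i+j$. Thus either $\rho/\nu$ is a positive geometric sequence, or $\rho$ is $\delta_0$ or $\delta_K$.
\end{proof}

Let $\Theta$ be $T\ell$ times the law of $(t,x,h,u)$. Over $W$ we have $h=H(t,x)$, so there
\[
\Theta=dt\,dx\,\delta_{H(t,x)}(dh)\,\vartheta_{t,x}(du)
\]
for some probability kernel $\vartheta$. A bar denotes integration with respect to $\vartheta_{t,x}$. We claim that a.e.\ on $W$
\begin{equation}\label{mv}
\bar u=\partial_xH,\qquad\overline{J}=-\partial_tH .
\end{equation}
The first identity follows by summation by parts. For the second, let $\phi$ be smooth with support in the interior of $W$, and use $F_t=\beta\sum_i\phi(t,i/N)h_i/N$ in \eqref{FK}. A move in window $k$ changes $F_t$ by $-\beta\phi(t,k/N)d(\sigma,\sigma')/N+O(N^{-2})$. Dividing \eqref{FK} by $N$ and passing to the limit gives $\beta\int(\phi\overline J-H\partial_t\phi)\le I_W$. Since $\beta\in\R$ is arbitrary, the integral vanishes.

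\subsection{Localized descent and the upper bound}

\begin{proposition}\label{prop:descent}
Let $\phi(t,x,h)$ be smooth, take values in $[0,1]$, and vanish for $(t,x)$ outside a compact subset of the interior of $W$. Then
\begin{equation}\label{descent}
-\int\big[s\,\partial_t\phi+q\,\partial_x\phi+(uq-Js)\,\partial_h\phi\big]\,d\Theta\le I_W .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\eps\in(0,\frac12)$. Let $\psi=\eps+(1-2\eps)\phi$ and $\psi_i=\psi(t,i/N,h_i/N)$. Let $\pi_i(\eta)$ be the conditional probability under $\mu_t$ of the value $\eta_{i+1}$ given $\eta_1,\dots,\eta_i$. We apply \eqref{FK} to
\[
F_t\doteq\sum_{i=0}^{M-1}\psi_i\log\frac{\pi_i}{\nu(\eta_{i+1})} .
\]
At times $0$ and $T$ all weights equal $\eps$, and the chain rule gives $E[F_T-F_0]\ge-C\eps N$. Since $\psi_i$ is a function of $\eta_1,\dots,\eta_i$, we have $E[\psi_i\,\partial_t\log\pi_i]=0$. Lemma \ref{lem:loceq} then gives
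\begin{equation}\label{timeterm}
\frac1N\int_0^TE[\partial_tF_t]\,dt\to\int s\,\partial_t\psi\,d\Theta .
\end{equation}

Consider a move $\eta\to\eta'$ in window $k$. It does not affect the terms of $F_t$ with $i<k$. For $i\ge k+r$ it does not affect $\psi_i$ or $\eta_{i+1}$. The change $\Delta_{\rm far}$ in the sum of the latter terms therefore satisfies
\[
E[e^{\Delta_{\rm far}}\mid\eta_1,\dots,\eta_{k+r}]
=\sum_{\eta_{k+r+1},\dots,\eta_M}\ \prod_{i\ge k+r}\pi_i(\eta)^{1-\psi_i}\pi_i(\eta')^{\psi_i}\le1 .
\]
The inequality follows by summing over $\eta_M,\eta_{M-1},\dots$ in turn and using H\"older's inequality each time.

To treat the remaining $r$ terms, condition on $\eta_1,\dots,\eta_k$. For $0\le j<r$ let
\[
\iota_j(\sigma)\doteq\log\frac{\Pi_k(\sigma_{j+1}\mid\sigma_1,\dots,\sigma_j)}{\nu(\sigma_{j+1})},\qquad
a_j(\sigma)\doteq j\,\partial_x\psi+(\sigma_1+\dots+\sigma_j)\,\partial_h\psi,
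\]
with the derivatives evaluated at $(t,k/N,h_k/N)$. When the window contains $\sigma$, the weight $\psi_{k+j}$ has the value $\psi_{k+j}(\sigma)=\psi_k+a_j(\sigma)/N+O(N^{-2})$. The conditional expectation of $e^{-F_t}\cL_ke^{F_t}$ is at most
\begin{equation}\label{local}
\sum_{\sigma,\sigma'}c(\sigma,\sigma')\Big[\nu(\sigma)\exp\sum_j\big\{(1-\psi_{k+j}(\sigma))\iota_j(\sigma)+\psi_{k+j}(\sigma')\iota_j(\sigma')\big\}-\Pi_k(\sigma)\Big].
\end{equation}
The $\iota_j$ are bounded above and their coefficients lie in $[\eps,1-\eps]$. So the exponential has bounded second derivatives with respect to these coefficients, uniformly in $\Pi_k$. Put $\varrho(\sigma)=\Pi_k(\sigma)/\nu(\sigma)$ and $Y=\nu(\sigma)\varrho(\sigma)^{1-\psi_k}\varrho(\sigma')^{\psi_k}$. By Taylor's formula, \eqref{local} equals
\[
\sum_{\sigma,\sigma'}c(\sigma,\sigma')\big(Y-\Pi_k(\sigma)\big)+\frac{\Gamma_k}N+O(N^{-2}),
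\]
where
\[
\Gamma_k\doteq\sum_{\sigma,\sigma'}c(\sigma,\sigma')\,Y\sum_j\big[a_j(\sigma')\iota_j(\sigma')-a_j(\sigma)\iota_j(\sigma)\big].
\]

Since $Y\le\nu(\sigma)((1-\psi_k)\varrho(\sigma)+\psi_k\varrho(\sigma'))$, the first sum is at most $\psi_k\sum_\sigma\Pi_k(\sigma)e(\sigma)$. By Lemma \ref{lem:g} and summation by parts,
\[
\sum_kE[\psi_ke_k]=\frac1N\sum_kE\big[(\partial_x\psi+\eta_{k+1}\partial_h\psi)g_{k+1}\big]+r_N ,
\]
where $|r_N|\le C\eps+O(1/N)$. The time integral of the main term converges to $\int(G\,\partial_x\psi+uG\,\partial_h\psi)\,d\Theta$.

Next, $|\iota_j(\sigma)|\le C+|\log\Pi_k(\sigma)|$. Hence $\Gamma_k$ extends to a bounded continuous function of $(t,k/N,h_k/N,\Pi_k)$, in which the summands with $\Pi_k(\sigma)\Pi_k(\sigma')=0$ vanish. We evaluate it at $\Pi_k=\nu_u$. For $u\in\{0,K\}$ it is zero. For $0<u<K$ we have $Y=\nu_u(\sigma)$ and $\iota_j(\sigma)=\lambda\sigma_{j+1}-\Lambda$. Because $|\sigma|=|\sigma'|$, the inner sum is
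\[
\lambda\,d(\sigma,\sigma')\,\partial_x\psi+\Big(\Lambda\,d(\sigma,\sigma')-\frac\lambda2\sum_j\big((\sigma_j')^2-\sigma_j^2\big)\Big)\partial_h\psi .
\]
The last sum contributes a multiple of $\langle\cL\eta_0^2\rangle_u=0$. So the value of $\Gamma_k$ is $\lambda J\,\partial_x\psi+\Lambda J\,\partial_h\psi$. Using \eqref{thermo}, we conclude that
\[
\limsup_N\int_0^TE[e^{-F_t}\cL e^{F_t}]\,dt\le\int\big[q\,\partial_x\psi+(uq-Js)\,\partial_h\psi\big]\,d\Theta+C\eps .
\]
Insert this and \eqref{timeterm} into \eqref{FK} divided by $N$, and let $\eps\to0$.
\end{proof}

\begin{theorem}\label{thm:upper}
Assume Condition \ref{cond:basic}. For every $H\in\K$,
\begin{equation}\label{locupper}
\inf_{\mathcal U\ni H}\limsup_{N\to\infty}\frac1N\log P(H^N\in\mathcal U)\le-I(H),
\end{equation}
where the infimum is over neighborhoods of $H$. Consequently, for every closed set $\mathcal C$, $\limsup_NN^{-1}\log P(H^N\in\mathcal C)\le-\inf_{\mathcal C}I$.
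\end{theorem}

\begin{proof}
The left side of \eqref{locupper} is $-\sup_WI_W$, and we may assume it is finite. Fix $W$ and a smooth $\phi_0(t,x)\in[0,1]$ supported in its interior. Let $\chi:\R\to[-1,1]$ be smooth with $\chi(z)=z$ for $|z|\le\frac12$. Let $\zeta_\delta$ be a mollification of $H$ with $|\zeta_\delta-H|<\delta/2$ on the support of $\phi_0$. The gradients of $\zeta_\delta$ are bounded and converge a.e.\ to that of $H$. Apply \eqref{descent} to
\[
\phi=\tfrac12\phi_0(t,x)\big[1+\chi\big((\zeta_\delta(t,x)-h)/\delta\big)\big],
\]
multiply by $2\delta$, and let $\delta\to0$. By \eqref{mv}, the result is
\[
\int\phi_0\big[(\overline{uq}-\bar u\,\bar q)-(\overline{Js}-\overline J\,\bar s)\big]\,dt\,dx\le0 .
\]
The bracket is one half of the integral against $\vartheta_{t,x}(du)\vartheta_{t,x}(dw)$ of
\begin{multline*}
(u-w)(q(u)-q(w))-(J(u)-J(w))(s(u)-s(w))\\
=\frac12\int_w^u\!\!\int_w^u(\lambda(z)-\lambda(z'))(J'(z)-J'(z'))\,dz\,dz' .
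\end{multline*}
This is positive for $u\ne w$. Thus $\vartheta_{t,x}$ is the point mass at $\partial_xH$ for a.e.\ $(t,x)\in W$, and \eqref{mv} shows that $H$ solves \eqref{HJ} there. Now \eqref{descent} with $\phi=\phi_0$ says that $m_H(\phi_0)\le I_W$. Since $W$ and $\phi_0$ are arbitrary, \eqref{locupper} follows. The bound for closed sets follows by covering the compact set $\mathcal C\cap\K$.
\end{proof}

\section{Entropy Production in Backward Cones}\label{sec:paths}

This section is deterministic except for its last corollary. For $v,a\in\R$ define
\begin{gather}
L(v)\doteq\max_{0\le u\le K}\,(vu-J(u)),\nonumber\\
\gamma(v,a)\doteq\int_\R\big(vu(\lambda)-a-J(u(\lambda))\big)^+\,d\lambda .\label{gamma}
\end{gather}
Then $\gamma(v,a)=0$ if and only if $a\ge L(v)$. Also $\gamma(v,a)$ is finite if and only if $a\ge\max(0,vK)$, and in that case
\[
\gamma(v,a)\le\gamma_*\doteq\int_\R|J(u(\lambda))|\,d\lambda<\infty .
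\]
If $0<\gamma(v,a)<\infty$, the equation $vu-J(u)=a$ has two roots $u_-<u_+$ in $[0,K]$. Integration by parts gives
\begin{equation}\label{jump}
\gamma(v,a)=q(u_+)-q(u_-)-v\,(s(u_+)-s(u_-)).
\end{equation}
So $\gamma(v,a)$ is the rate of entropy production at a nonentropic shock that moves with speed $v$, and along which the height grows at rate $a$.

Let $H$ satisfy $I(H)<\infty$. For $0<\tau\le t_0\le T$ and $x_0\in\R$, consider the open triangle
\[
\triangle=\triangle(t_0,x_0,\tau)\doteq\{(t,x):t>t_0-\tau,\ |x-x_0|<V(t_0-t)\}.
\]
To each $y$ with $|y-x_0|\le V\tau$ we associate
\[
v_y\doteq\frac{x_0-y}{\tau},\qquad a_y\doteq\frac{H(t_0,x_0)-H(t_0-\tau,y)}{\tau}.
\]

\begin{lemma}\label{lem:plane}
Let $\chi:\R\to[0,1]$ be measurable with compact support. There is $y$ with $|y-x_0|\le V\tau$ such that
\begin{equation}\label{plane}
\tau\int\chi(\lambda)\big(v_yu(\lambda)-a_y-J(u(\lambda))\big)\,d\lambda\le m_H^+(\triangle).
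\end{equation}
\end{lemma}

\begin{proof}
We may assume $\theta\doteq\int\chi>0$. By the intermediate value theorem, there is an interval $[\lambda_1,\lambda_2]$ of length $\theta$ over which $u(\lambda)$ has integral $\int\chi u\,d\lambda$. Let $u_i=u(\lambda_i)$. The function $J$ lies below its chord on $[u_1,u_2]$ and above it elsewhere. Hence $\int\chi J\,d\lambda\ge\int_{\lambda_1}^{\lambda_2}J\,d\lambda$, and it suffices to treat $\chi=1_{[\lambda_1,\lambda_2]}$.

For $i=1,2$ set
\[
s_i(u)\doteq\int_{u_i}^u(\lambda(z)-\lambda_i)\,dz,\qquad q_i(u)\doteq\int_{u_i}^u(\lambda(z)-\lambda_i)J'(z)\,dz .
\]
Then $|q_i|\le Vs_i$. Evaluating at $u=\partial_xH$, we have $\partial_ts_i+\partial_xq_i=m_H$, because $\partial_tu+\partial_xJ(u)=0$. We also have
\begin{equation}\label{ratio}
s_2q_1\le s_1q_2
\end{equation}
(compare \cite{Leg}). To see this, note that $q_i/s_i$ is the mean of the increasing function $J'$ under the density proportional to $|\lambda(z)-\lambda_i|$ on the interval between $u_i$ and $u$. If $u_1\le u\le u_2$, the two intervals are ordered. Otherwise the ratio of the second density to the first is nondecreasing. In both cases the second law dominates the first stochastically.

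Define
\[
Z(t,x)\doteq\int_{\lambda_1}^{\lambda_2}\big(xu(\lambda)-tJ(u(\lambda))-H(t,x)\big)\,d\lambda .
\]
By \eqref{thermo}, $\partial_xZ=s_2-s_1$ and $\partial_tZ=q_1-q_2$ a.e. The left side of \eqref{plane} is $Z(t_0,x_0)-Z(t_0-\tau,y)$. Let $z_0$ be the maximum of $Z$ on the base of $\triangle$. We must show that $Z(t_0,x_0)-z_0\le m_H^+(\triangle)$.

Let $\Phi$ be smooth and convex, with $0\le\Phi'\le1$, $\Phi=0$ on $(-\infty,z_0+\eps]$, and $\Phi(z)\ge z-z_0-2\eps$. Let $\alpha\in[0,1]$ be a smooth nondecreasing function of $V(t_0-t)-|x-x_0|$ which vanishes unless this quantity exceeds some positive number. Let $\rho(x)$ increase smoothly from $0$ to $1$, and put $\rho_1=1-\rho$ and $\rho_2=\rho$.

The functions $\alpha\rho_i\Phi'(Z)1_\triangle$ are Lipschitz and compactly supported in $\triangle$. By mollification they are admissible test functions for $\partial_ts_i+\partial_xq_i=m_H$. Since $s_i\partial_tZ+q_i\partial_xZ=s_2q_1-s_1q_2$ for both $i$, adding the two identities gives
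\begin{align*}
\int_\triangle\alpha\Phi'(Z)\,dm_H={}&-\int_\triangle\Phi'(Z)\sum_i\rho_i(s_i\partial_t\alpha+q_i\partial_x\alpha)\\
&+\int_\triangle\alpha\Phi''(Z)(s_1q_2-s_2q_1)+\int_\triangle\alpha\rho'\,\partial_t\Phi(Z).
\end{align*}
The first term on the right is nonnegative because $|q_i|\le Vs_i$, and the second by \eqref{ratio}. The left side is at most $m_H^+(\triangle)$. Let $\alpha$ increase to $1$ on $\triangle$, and then let $\rho'$ concentrate at $x_0$. The last term tends to $\Phi(Z(t_0,x_0))$. Letting $\eps\to0$ completes the proof.
\end{proof}

The point $y$ in Lemma \ref{lem:plane} depends on $\chi$. We remove this dependence by a form of Blackwell's approachability argument \cite{Bla}.

\begin{proposition}\label{prop:segment}
There is $y$ with $|y-x_0|\le V\tau$ such that $\tau\gamma(v_y,a_y)\le m_H^+(\triangle)$.
\end{proposition}

\begin{proof}
Fix $B<\infty$ and a smooth convex $\Phi$ that vanishes on $(-\infty,0]$ and has $0\le\Phi'\le1$ and $\Phi''$ bounded. Let $t_k=t_0-k\tau/n$. We choose $x_1,\dots,x_n$ successively. Write
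\[
S_k(\lambda)\doteq(x_0-x_k)u(\lambda)-\big(H(t_0,x_0)-H(t_k,x_k)\big)-(t_0-t_k)J(u(\lambda)).
\]
Given $x_k$, obtain $x_{k+1}$ from Lemma \ref{lem:plane}, applied to $\triangle_k=\triangle(t_k,x_k,\tau/n)$ and $\chi=\Phi'(S_k)1_{[-B,B]}$. Since $|S_{k+1}-S_k|\le C/n$,
\[
\int_{-B}^B\big(\Phi(S_{k+1})-\Phi(S_k)\big)\,d\lambda\le m_H^+(\triangle_k)+C/n^2 .
\]
The $\triangle_k$ are disjoint subsets of $\triangle$, and $S_0=0$. Thus $y=x_n$ satisfies
\[
\int_{-B}^B\Phi\big(\tau(v_yu-a_y-J)\big)\,d\lambda\le m_H^+(\triangle)+C/n .
\]
Let $n\to\infty$, and then let $B\uparrow\infty$ and $\Phi(z)\uparrow z^+$. Compactness of the range of $y$ and Fatou's lemma give the result.
\end{proof}

Define the Hopf--Lax operator by $\mathcal S_\tau f(x)\doteq\min_{|y-x|\le V\tau}\{f(y)+\tau L((x-y)/\tau)\}$. Every Lipschitz a.e.\ solution of \eqref{HJ} with slopes in $[0,K]$ satisfies
\begin{equation}\label{sub}
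H(t+\tau,\cdot)\le\mathcal S_\tau H(t,\cdot),
\end{equation}
because $\partial_tH+v\,\partial_xH\le L(v)$ a.e.\ for each $v$. The law of large numbers, which we need both for the process and for its adjoint, now follows.

\begin{corollary}\label{cor:lln}
The function $I$ has exactly one zero, namely $H(t,\cdot)=\mathcal S_tH_0$, and $H^N$ converges to it in probability. For all $\tau,\ell>0$,
\[
\sup_{|x|\le\ell}|H^N(\tau,x)-\mathcal S_\tau H^N(0,\cdot)(x)|\to0
\]
in probability, uniformly in the initial configuration.
\end{corollary}

\begin{proof}
If $I(H)=0$, Proposition \ref{prop:segment} with $\tau=t_0$ gives $y$ with $a_y\ge L(v_y)$. Together with \eqref{sub}, this shows that $H(t,\cdot)=\mathcal S_tH_0$. By \eqref{locupper}, every other point of $\K$ has a neighborhood of exponentially small probability. Compactness of $\K$ gives the existence of a zero and the convergence. Uniformity follows by passing to subsequences, since the initial profiles that vanish at the origin lie in a compact set.
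\end{proof}

\section{Attractive Systems}\label{sec:attr}

In this section Conditions \ref{cond:basic} and \ref{cond:attr} both hold.

\subsection{Stability of height differences}

Couple two copies $\eta,\tilde\eta$ of the process in the usual way. A jump from $i$ to $j$ is made by both copies at the smaller of the two rates, and by the faster copy alone at the excess rate. When jumps are longer than one site, this coupling does not preserve the order of heights. We need a superexponential version of the macroscopic stability property of Bramson and Mountford \cite{BM}.

\begin{lemma}\label{lem:stab}
Suppress all clocks outside an interval of $M\le CN$ sites, and let $D_i=h_i-\tilde h_i$. For each $\delta>0$, the probability that $\max_iD_i(\tau)>\max_iD_i(0)+\delta N$ is superexponentially small, uniformly in the initial configurations.
\end{lemma}

\begin{proof}
Call $\nabla D_i\doteq\eta_i-\tilde\eta_i$ the discrepancy at $i$. By monotonicity of $b$, a jump of $\eta$ alone from $i$ to $j$ requires $\nabla D_i>0$ or $\nabla D_j<0$, and symmetrically for $\tilde\eta$. Hence $\sum_i|\nabla D_i|$ never increases. Call a jump that decreases it an annihilation. There are at most $KM$ annihilations. Call a jump \emph{mixed} if, just before it, the closed interval between its endpoints contains discrepancies of both signs. Let $\mathcal N$ be the number of mixed jumps up to time $\tau$.

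Say that variables $Y_N$ are negligible if $P(Y_N>\eps N^2)$ is superexponentially small for every $\eps>0$. We first show that $\mathcal N$ is negligible. If an increasing jump process $Y$ has jumps at most $B$ and compensator $\hat Y$, then
\[
E\,e^{(Y-(e-1)\hat Y)/B}\le1,\qquad E\,e^{((1-e^{-1})\hat Y-Y)/B}\le1 .
\]
So $Y$ is negligible if and only if $\hat Y$ is.

Fix a large $n$. For a pair of words $\omega\in\X^n\times\X^n$, let $O(\omega)$ be $N$ times the time during which $\omega$ occupies an interval of $n$ sites, summed over all such intervals at distance at least $r$ from the ends. If an annihilation has positive rate in $\omega$, then $O(\omega)$ is negligible.

Suppose next that the coupled dynamics takes $\omega$ to $\omega'$ with positive rate, and that $O(\omega')$ is negligible. The number of exits from $\omega'$ has compensator at most $CO(\omega')$, so it is negligible. The number of entries exceeds it by at most $M$. Thus the number of transitions from $\omega$ to $\omega'$ is negligible, and so is $O(\omega)$. By induction, $O(\omega)$ is negligible whenever an annihilation can be reached from $\omega$.

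Now let $\omega$ have opposite discrepancies at two sites within distance $r$ of its center. For large $n$, a directed path of allowed jumps joins these sites inside the interval. Along each edge of the path there is a coupled transition of positive rate in which every copy that can jump does so, provided at least one can. Repeating such transitions packs both copies toward the end of the path. Packed configurations are ordered, so an annihilation has occurred. The compensator of $\mathcal N$ is bounded by $CN$ plus a constant times the sum of $O(\omega)$ over these $\omega$. Hence $\mathcal N$ is negligible.

Let $D^*=\max_iD_i(0)$. Let $\Phi$ be nondecreasing, zero on $(-\infty,0]$ and positive on $(0,\infty)$, with two bounded continuous derivatives. Put
\[
\mathcal T\doteq\sum_i\Big|\Phi\Big(\frac{D_i-D^*}N\Big)-\Phi\Big(\frac{D_{i-1}-D^*}N\Big)\Big| ,
\]
which is zero initially. In a jump that is not mixed, $D$ is monotone on the affected interval both before and after the jump, with the same end values. So $\mathcal T$ is unchanged. In a mixed jump at $i$, the affected terms add up to $N^{-1}\Phi'((D_i-D^*)/N)\sum_j|\nabla D_j|+O(N^{-2})$, and the sum of the $|\nabla D_j|$ does not increase. Therefore $\mathcal T(\tau)\le C\mathcal N/N^2$. Since $D$ is constant at the left end of the system, $\mathcal T(\tau)\ge\Phi((\max_iD_i(\tau)-D^*)/N)$. The lemma follows.
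\end{proof}

\subsection{The cost of a single segment}

\begin{proposition}\label{prop:plant}
Let $\gamma(v,a)<\infty$ and $\tau,\eps>0$. Then
\[
\liminf_{N\to\infty}\frac1N\log\inf_\eta P_\eta\big(H^N(\tau,v\tau)\le H^N(0,0)+a\tau+\eps\big)\ge-\tau\gamma(v,a).
\]
\end{proposition}

\begin{proof}
Write $\gamma=\gamma(v,a)$ and normalize $H^N(0,0)=0$. If $\gamma=0$, the probability tends to one by Corollary \ref{cor:lln}. Otherwise let $u_\pm$ be as in \eqref{jump}, and define
\[
\hat H(t,x)\doteq\max\{xu-tJ(u):u\in[0,u_-]\cup[u_+,K]\}.
\]
This is an a.e.\ solution of \eqref{HJ}, with $\hat H(t,vt)=at$ and with $\hat H(t,x)=Kx^+$ for $|x|\ge Vt$. Its density jumps from $u_-$ to $u_+$ on the line $x=vt$. Elsewhere the density consists of constants and centered rarefaction fans. By \eqref{jump}, its entropy production is the measure $\gamma\,dt$ on that line.

Let $u_*$ be the mean of $\nu$ and take $\ell>2V\tau$. Let $f_1$ equal $\hat H(\tau,\cdot)$ on $[-\ell,\ell]$ and have slope $u_*$ outside. Its slope jumps downward at $\pm\ell$. For the concave flux $-J$ such jumps open into rarefaction fans. Adding these two fans to $\hat H(\tau-t,x)$ gives an a.e.\ solution $H^*$ of $\partial_tH^*=J(\partial_xH^*)$ on $[0,\tau]$ with $H^*(0,\cdot)=f_1$. Its entropy production is $-\gamma\,dt$ on a segment and zero elsewhere.

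Two conclusions follow. First, $H^*$ is a zero of the rate function of the adjoint process. By the reflected form of Corollary \ref{cor:lln}, it is the limit of that process for every sequence of initial profiles tending to $f_1$. Second, let $f_0=H^*(\tau,\cdot)$ and $S(f)\doteq\int s(f')\,dx$. Since $s(u_*)=0$, both $S(f_0)$ and $S(f_1)$ are finite, and
\begin{equation}\label{diff}
S(f_1)-S(f_0)=\tau\gamma .
\end{equation}
Note also that $f_0(x)=Kx^+$ for $|x|\le\ell-V\tau$.

Under $\nu$, the profiles normalized to vanish at the origin satisfy the LDP in $C(\R)$ with rate function $S$, by Mogulskii's theorem \cite[Theorem 5.1.2]{DemZei}. Fix $\delta\in(0,1)$ with $3\delta\le\eps$. Choose a neighborhood $\mathcal U$ of $f_0$ whose elements are within $\delta$ of $f_0$ on $[-\ell,\ell]$, and whose $\nu$-probability is at most $e^{-N(S(f_0)-\delta)}$ for large $N$.

Consider the stationary process. Its time reversal is the stationary adjoint process. The latter starts in any given neighborhood of $f_1-f_1(0)$ with probability at least $e^{-N(S(f_1)+o(1))}$. If this neighborhood is small, it then stays close to $H^*-f_1(0)$ with probability at least $\frac12$. Reading this event forward in time,
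\[
P_\nu\big(H^N(0,\cdot)\in\mathcal U,\ H^N(\tau,v\tau)\le a\tau+\delta\big)\ge e^{-N(S(f_1)+\delta)}
\]
for large $N$. By \eqref{diff}, there is a configuration $\tilde\eta$ with profile in $\mathcal U$ such that
\begin{equation}\label{good}
P_{\tilde\eta}\big(H^N(\tau,v\tau)\le a\tau+\delta\big)\ge e^{-N(\tau\gamma+2\delta)} .
\end{equation}

Every normalized profile is at most $Kx^+$. So the initial profile of an arbitrary $\eta$ exceeds that of $\tilde\eta$ by at most $\delta$ on $|x|\le\ell-V\tau$. Suppress the clocks outside this interval. If $\ell$ was chosen large enough, Lemma \ref{lem:clocks}(b) shows that for either initial state this changes the law of $H^N(\tau,v\tau)$ by at most $Ce^{-N(\tau\gamma+3)}$ in total variation. Lemma \ref{lem:stab} and \eqref{good} now give
\[
\inf_\eta P_\eta\big(H^N(\tau,v\tau)\le a\tau+3\delta\big)\ge\tfrac12e^{-N(\tau\gamma+2\delta)}
\]
for large $N$. Since $\delta$ can be taken arbitrarily small, the result follows.
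\end{proof}

\subsection{The large deviation principle}

We can now prove the main result of the paper. Proposition \ref{prop:plant} only pushes the height down. To avoid pushing it too far, we use it only when the height is not already below its target.

\begin{theorem}\label{thm:ldp}
Assume Conditions \ref{cond:basic} and \ref{cond:attr}, and let $H^N(0,\cdot)\to H_0$ locally uniformly. Then $\{H^N\}$ satisfies the LDP in $D([0,T]:C(\R))$ with speed $N$ and good rate function $I$.
\end{theorem}

\begin{proof}
Let $I(H)<\infty$, $W=[0,T]\times[-\ell,\ell]$ and $\delta>0$. We will show that
\begin{equation}\label{lower}
\liminf_{N\to\infty}\frac1N\log P(\|H^N-H\|_W\le C\delta)\ge-I(H),
\end{equation}
with $C$ depending only on $K$ and $C_0$. Together with Theorem \ref{thm:upper}, this gives the LDP. It also identifies $I(H)$ with the decay rate of small neighborhoods of $H$. So $I$ is lower semicontinuous, and its level sets are closed subsets of $\K$.

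Choose a $\delta$-dense set $\mathcal Z\subset W$ of $n$ points whose times are rational multiples of $T$. Choose $v_*\ge V$ with $\kappa(v_*)>n\gamma_*+1$. Let $\tau<1$ be small and such that $T$ and all times in $\mathcal Z$ are of the form $t_k=k\tau$.

\medskip
\noindent\emph{Step 1: a network of segments.} We define finite sets $X_k\subset\R$ by backward induction, starting at time $T$. The candidates at time $t_k$ are the positions of the points of $\mathcal Z$ with that time, and the parents of the points of $X_{k+1}$. Let $X_k$ be a maximal set of candidates with mutual distances greater than $3v_*\tau$. Each discarded candidate is within $3v_*\tau$ of a point of $X_k$. For $k\ge1$ and $x\in X_k$, let the parent $y(x)$ be given by Proposition \ref{prop:segment} for $\triangle(t_k,x,\tau)$. Let $\gamma_{k,x}$ be the corresponding value of $\gamma$.

Each $X_k$ has at most $n$ points, and at most $n$ candidates are discarded in total. All points lie in $[-\ell-VT,\ell+VT]$. The triangles are disjoint, so
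\begin{equation}\label{budget}
\sum_{k\ge1}\sum_{x\in X_k}\tau\gamma_{k,x}\le I(H),\qquad\gamma_{k,x}\le\gamma_* .
\end{equation}

\noindent\emph{Step 2: one time step.} Let $\cE\doteq H^N-H$, and condition on the state at time $t_{k-1}$. Call $x\in X_k$ \emph{active} if $\cE(t_{k-1},y(x))\ge0$. Let $B_k$ be the event that the following hold, where $x'$ ranges over $|x'|\le\ell+VT$.
\begin{enumerate}
\item[(i)] $|H^N(t,x')-H^N(t',x')|\le C_0|t-t'|+\tau^2$ for $t,t'\in[t_{k-1},t_k]$.
\item[(ii)] $\cE(t_k,x)\le\cE(t_{k-1},y(x))+\tau^2$ for every active $x$.
\item[(iii)] $H^N(t_k,x')\ge\mathcal S_\tau H^N(t_{k-1},\cdot)(x')-\tau^2$ whenever $x'$ is farther than $2v_*\tau$ from every active point.
\end{enumerate}
We claim that, uniformly in the state at time $t_{k-1}$,
\begin{equation}\label{step}
P\big(B_k\mid h(t_{k-1})\big)\ge\exp\Big\{-N\Big(\sum_{x\in X_k}\tau\gamma_{k,x}+o(1)\Big)\Big\}.
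\end{equation}

For each active $x$, consider the system that uses only the clocks in $[x-v_*\tau,x+v_*\tau]$. Consider also the system that uses only the clocks outside all these intervals. The intervals are disjoint, so these systems are independent. By Lemma \ref{lem:clocks}(b), outside an event of probability $Ce^{-N\tau\kappa(v_*)}$, they reproduce the values of $H^N(t_k,\cdot)$ that appear in (ii) and (iii) respectively.

By Proposition \ref{prop:plant} and the choice of $v_*$, the system attached to $x$ satisfies (ii) with probability at least $e^{-N(\tau\gamma_{k,x}+o(1))}$. By Corollary \ref{cor:lln}, the outside system satisfies (iii) with probability tending to one. The product of these probabilities is exponentially larger than $e^{-N\tau\kappa(v_*)}$. Since (i) fails only with superexponentially small probability, \eqref{step} follows. The Markov property and \eqref{budget} then give
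\[
P\Big(\bigcap_kB_k\Big)\ge e^{-N(I(H)+o(1))}.
\]

\noindent\emph{Step 3: closeness to $H$.} Suppose all the $B_k$ occur. The function $\cE$ is $K$-Lipschitz in space. With (i), this gives a constant $C_1$, depending on $v_*$ but not on $\tau$, such that
\begin{equation}\label{near}
|\cE(t_k,x')-\cE(t_{k-1},y)|\le C_1\tau\qquad\text{if }|x'-y|\le3v_*\tau .
\end{equation}
Take $N$ so large that $|\cE(0,\cdot)|\le C_1\tau$ on $[-\ell-VT,\ell+VT]$.

For $x\in X_k$, use (ii) if $x$ is active and \eqref{near} if it is not. In both cases
\[
\cE(t_k,x)\le\max\{\cE(t_{k-1},y(x))+\tau^2,\ C_1\tau\}.
\]
Follow a point of $\mathcal Z$ backward through parents, replacing each discarded candidate by a nearby retained one. There are at most $n$ replacements and $T/\tau$ steps. Hence $\cE\le(C_1+T+3nKv_*)\tau$ on $\mathcal Z$.

For the opposite bound, let $|x'|\le\ell+V(T-t_k)$. If $x'$ is within $2v_*\tau$ of an active point, then \eqref{near} gives $\cE(t_k,x')\ge-C_1\tau$. Otherwise (iii) and \eqref{sub} give
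\[
\cE(t_k,x')\ge\min_{|y-x'|\le V\tau}\cE(t_{k-1},y)-\tau^2 .
\]
By induction on $k$, $\cE\ge-(C_1+T)\tau$ on $\mathcal Z$.

Thus $|\cE|\le\delta$ on $\mathcal Z$ if $\tau$ was chosen small enough. Summing (i) over $k$ shows that $H^N$ is $C_0$-Lipschitz in time up to an error $(T+2)\tau$. Since $\mathcal Z$ is $\delta$-dense, $\|\cE\|_W\le C\delta$. This proves \eqref{lower}.
\end{proof}

The same estimates give the tail of the height at one point.

\begin{corollary}\label{cor:point}
Under the conditions of Theorem \ref{thm:ldp}, for $x,z\in\R$,
\[
\lim_{\eps\downarrow0}\liminf_{N\to\infty}\frac1N\log P\big(H^N(T,x)\le z+\eps\big)
=-\min_{|y-x|\le VT}T\gamma\Big(\frac{x-y}T,\frac{z-H_0(y)}T\Big),
\]
and the same is true with $\limsup$ in place of $\liminf$.
\end{corollary}

\begin{proof}
The lower bound follows from Proposition \ref{prop:plant}. The upper bound follows from Theorem \ref{thm:upper} and Proposition \ref{prop:segment} with $t_0=\tau=T$, since $\gamma$ is lower semicontinuous and nonincreasing in $a$.
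\end{proof}

As an example, take an exclusion process with $\bar p<0$ and $H_0(x)=x^+$. At $x=0$ and $z=|\bar p|T(1-w)/4$, with $0<w<1$, the minimum is attained at $y=0$ and equals
\[
|\bar p|\,T\big(\sqrt w-(1-w)\operatorname{artanh}\sqrt w\big).
\]
For nearest neighbor jumps this is the rate found in \cite{DZ}. More generally, Theorem \ref{thm:ldp} shows that the large deviations of an exclusion process at speed $N$ depend on the jump law only through its mean.

\begin{remark}
\emph{Attractiveness enters only through Lemma \ref{lem:stab}. Under Condition \ref{cond:basic} alone, time reversal still gives \eqref{good} for some configuration close to the step profile. What we have not shown in that generality is that all configurations do equally well. Theorem \ref{thm:ldp} holds, with the same proof, for any model satisfying Condition \ref{cond:basic} and the conclusion of Proposition \ref{prop:plant}.}

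\emph{Convexity of the flux plays a more basic role. It is the reason that the single entropy $s$, the only one supplied by the descent of relative entropy, suffices both to exclude oscillations and to single out the viscosity solution. Fluxes with inflection points, and systems in higher dimensions, are not covered by the argument.}
\end{remark}

\end{document}
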